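\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
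\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Aperiodic order and arithmeticity]{Aperiodic order and arithmeticity:\\ Sets of finite local complexity in Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Margulis' arithmeticity theorem from lattices to sets of finite local complexity (FLC). Let $G$ be a simple Lie group of higher rank, and consider an FLC subset whose punctured hull carries an ergodic invariant probability measure. We prove that the group generated by its differences contains an arithmetic group, and that the hull factors onto an arithmetic homogeneous space. Up to arbitrarily small density, typical members of the hull are covered by finitely many translates of a \emph{tilted} model set. The tilt is a non-abelian phenomenon, and it can be read off from the auto-correlation. No approximate group structure is assumed, nor uniform discreteness of the difference set. We also prove that a simply connected nilpotent Lie group contains an FLC Delone set if and only if its Lie algebra is defined over a number field. In particular, there are nilpotent Lie groups without any FLC Delone set.
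\end{abstract}
\maketitle

\section{Introduction}

A point set has finite local complexity if it displays only finitely many patterns of each size. This is the weakest of the usual regularity conditions in aperiodic order, and in Euclidean space it has no arithmetic content. Every bi-infinite sequence of two gap lengths produces such a set on the line, and there are self-similar examples with weakly mixing hull \cite{Sol}. Structure appears under the much stronger hypothesis that the difference set is uniformly discrete. By the theorems of Meyer \cite{Meyer} and Lagarias \cite{Lag}, a relatively dense set with this property lies in a model set.

Bj\"orklund, Hartnick and Pogorzelski \cite{BHP} defined an auto-correlation for every set of finite local complexity in a locally compact group whose punctured hull has an invariant probability measure. They showed that regular model sets belong to this class, and they noted the lack of a non-abelian classification theorem. Such theorems have since been found for \emph{approximate lattices} \cite{BH}. Hrushovski \cite{Hr} and Machado \cite{MaHigher} proved arithmeticity in semisimple groups. Machado also treated nilpotent groups \cite{MaNil}, linear groups \cite{MaLinear} and strong approximate lattices in general \cite{MaDef}, and he obtained versions of Lagarias' theorem \cite{MaLag}. All of these results assume at least that the difference set is uniformly discrete. In view of the Euclidean examples, one would expect no structure theory without this assumption.

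We show that this expectation is wrong. The article has three aims:
\begin{enumerate}
\item to construct sets of finite local complexity in simple Lie groups which have an auto-correlation, but are far from model sets;
\item to prove that in higher rank this construction and the classical one account for all such sets, up to arbitrarily small density;
\item to determine which nilpotent Lie groups contain a Delone set of finite local complexity.
\end{enumerate}

\subsection{Measured FLC sets}
Let $G$ be a connected Lie group. A subset $P_0\subset G$ has \emph{finite local complexity} (FLC) if $P_0^{-1}P_0$ is closed and discrete. It is an \emph{FLC Delone set} if in addition $P_0C=G$ for some compact set $C$. The \emph{hull} of $P_0$ is the closure of its set of left translates in the Chabauty--Fell topology. Removing the empty set gives the \emph{punctured hull} $X^\times$.

We call $(P_0,\nu)$ a \emph{measured FLC set} if $\nu$ is an ergodic $G$-invariant probability measure on $X^\times$, and we then write $P$ for a $\nu$-random element of $X^\times$. If a discrete set $Q\subset G$ depends measurably and equivariantly on $P$, its \emph{density} is defined by $\int|Q\cap B|\,d\nu=\dens(Q)\,m_G(B)$. In these terms the auto-correlation of \cite{BHP} is
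\[
\eta_\nu=\sum_{g\in P_0^{-1}P_0}\dens(P\cap Pg^{-1})\,\delta_g .
\]

\subsection{Tilted model sets}
By a \emph{higher rank group} we mean a connected simple Lie group $G$ with trivial centre and real rank at least two. Thus $G=\bG(\F)^0$, where $\F$ is $\R$ or $\C$ and $\bG$ is an absolutely simple adjoint $\F$-group.

Let $k$ be a number field which is dense in $\F$, let $v_0$ be the corresponding place, and let $\bG_k$ be a $k$-form of $\bG$. Let $\Gamma_G<G\cap\bG_k(k)$ be commensurable with $\bG_k(\cO_k)$. Galois conjugation gives a homomorphism
\[
\tau:\Gamma_G\to\prod_{v\mid\infty,\ v\ne v_0}\bG_k(k_v).
\]
The closure $H$ of its image is open (Lemma \ref{dense}), and its graph $\Gamma$ is a lattice in $G\times H$. We call $\Gamma_G$ an \emph{arithmetic group in $G$}, and $(G,H,\Gamma)$ an \emph{arithmetic cut-and-project scheme}. The group $\Gamma_G$ is discrete only if $H$ is compact.

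\begin{definition}
A \emph{tilt} is a continuous homomorphism $\theta:G\to H$. Given a tilt, we let $g\in G$ act on $Y:=(G\times H)/\Gamma$ by left multiplication with $(g,\theta(g))$. For $y=(g,h)\Gamma\in Y$ and a compact window $W\subset H$, the set
\[
P_y(W):=\{g\gamma\mid \gamma\in\Gamma_G,\ \theta(g\gamma)^{-1}h\,\tau(\gamma)\in W\}
\]
is called a \emph{tilted model set}.
\end{definition}

For trivial $\theta$ this is the usual cut-and-project construction. In general the lattice is cut along the graph of $\theta$. In abelian groups this gives nothing new, because the tilt can be undone by a shear of $G\times H$. A basic non-abelian example is
\[
\{\gamma\in\SL_3(\Z[\sqrt2])\mid \gamma^{-1}\tau(\gamma)\in W\}\subset\SL_3(\R).
\]
If a compact subgroup $M<H$ centralizes $\theta(G)$, then $G$ acts on $M\backslash Y$. If moreover $MW=W$, then $P_y(W)$ depends only on the image of $y$ in $M\backslash Y$.

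\subsection{Arithmeticity of FLC sets}
We write $m_Y$ for the $(G\times H)$-invariant probability measure on $Y$. Our main result is the following.

\begin{theorem}[Arithmeticity of FLC sets]\label{main1}
Let $(P_0,\nu)$ be a measured FLC set in a higher rank group $G$. Then there are an arithmetic cut-and-project scheme $(G,H,\Gamma)$, a tilt $\theta$ and a compact subgroup $M<H$ centralizing $\theta(G)$ with the following properties.
\begin{enumerate}[(i)]
\item The group generated by $P_0^{-1}P_0$ contains $\Gamma_G$.
\item There is a measurable $G$-equivariant map $\beta:X^\times\to M\backslash Y$ which sends $\nu$ to the image of $m_Y$.
\item For every $\eps>0$ there are a compact set $W=MW\subset H$ and a finite set $F\subset G$ such that
\[
\dens\big(P\setminus P_{\beta(P)}(W)F\big)<\eps .
\]
\end{enumerate}
Properties (ii) and (iii) determine $\Gamma_G$ up to conjugacy and commensurability.
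\end{theorem}

If $P_0$ is a lattice, then (i) is Margulis' arithmeticity theorem \cite{Mar}. The map $\beta$ is the counterpart of the parametrization map constructed in \cite{BHP} for regular model sets, with the difference that the scheme is now part of the conclusion. One cannot take $\eps=0$ in (iii); see Subsection \ref{SubsecExamples}. Since typical tilted model sets are themselves measured FLC sets, we obtain two characterizations.

\begin{corollary}\label{cor1}
Let $G$ be a higher rank group.
\begin{enumerate}[(i)]
\item A countable subgroup of $G$ contains a measured FLC set if and only if it contains an arithmetic group in $G$.
\item An ergodic probability measure preserving $G$-space admits an equivariant measurable map to the punctured hull of an FLC set if and only if it has a factor of the form $M\backslash Y$. The Poisson process on $G$ admits no such map.
\end{enumerate}
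\end{corollary}

\subsection{The tilt and the auto-correlation}
The auto-correlation tells us whether a measured FLC set comes from an ordinary model set.

\begin{theorem}[Detection of the tilt]\label{main2}
In the situation of Theorem \ref{main1} the following are equivalent.
\begin{enumerate}[(i)]
\item The tilt $\theta$ is trivial.
\item There are a uniformly discrete set $\Delta\subset G$ and an equivariant subset $Q\subset P$ of positive density such that $Q^{-1}Q\subset\Delta$ almost surely.
\item The coefficients $\eta_\nu(\{g\})$ do not tend to $0$ as $g\to\infty$.
\end{enumerate}
Every higher rank group contains measured FLC Delone sets for which these conditions fail.
\end{theorem}

\subsection{Existence of FLC Delone sets}
Outside the semisimple case, finite local complexity restricts the ambient group itself.

\begin{theorem}[Algebraicity of the ambient group]\label{main3}
Let $G$ be the identity component of a real linear algebraic group. Suppose that $G$ contains an FLC Delone set whose hull has an invariant probability measure. Then the Lie algebra of $G$ has a basis with algebraic structure constants.
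\end{theorem}

For amenable groups the invariant measure always exists. For nilpotent groups we get a complete answer.

\begin{corollary}\label{cor2}
A simply connected nilpotent Lie group contains an FLC Delone set if and only if its Lie algebra has a basis with algebraic structure constants. In particular, uncountably many nilpotent Lie groups of dimension $7$ contain no FLC Delone set.
\end{corollary}

For uniform approximate lattices this criterion is due to Machado \cite{MaNil}.

\subsection{Methods and scope}
An FLC set defines a cocycle over its hull with values in a countable subgroup of $G$. We apply to this cocycle Margulis' method of deducing arithmeticity from superrigidity, using the theorems of Zimmer \cite{Zim} and Ratner \cite{Rat}. Cocycle superrigidity was brought to approximate lattices by Machado \cite{MaHigher}. The closest precedent for our argument is the work of Lubotzky and Zimmer \cite{LZ}. They found arithmetic subgroups and arithmetic quotients from linear images of fundamental groups of compact $G$-manifolds, under an ``engaging'' hypothesis on the action.

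We have no such hypothesis, and our cocycle need not be integrable. Moreover, the group generated by $P_0^{-1}P_0$ is in general not arithmetic and may have transcendental traces. We therefore shrink the range of the cocycle one valuation at a time. Some of these valuations have infinite residue fields. Superrigidity over such fields was developed by Bader and Furman \cite{BF} and by Bader, Duchesne and L\'ecureux \cite{BDL}. We follow their ideas, and give a full proof of the statement that we need. The proof of Theorem \ref{main3} is modelled on the classical passage from infinitesimal rigidity to algebraicity, for which see \cite[Ch.~VI]{Rag}.

Our results on simple groups concern almost every member of the hull, and they do not cover rank one. An FLC Delone set need not have an invariant measure on its hull, but it always has an ergodic stationary measure for a given admissible random walk. By a theorem of Nevo and Zimmer \cite{NZ}, either this measure is invariant, so that Theorem \ref{main1} applies, or the hull factors onto a non-trivial flag manifold of $G$.

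\subsection{Organization of the article}
Section \ref{SecTilt} lists the results that we quote and studies tilted model sets. Section \ref{SecValued} treats cocycles over discretely valued fields. In Section \ref{SecParam} we prove Theorem \ref{main1} and Corollary \ref{cor1}, and in Section \ref{SecAuto} we prove Theorem \ref{main2}. Section \ref{SecAlg} contains the proofs of Theorem \ref{main3} and Corollary \ref{cor2}.

\subsection{Notational conventions}
Until Section \ref{SecAlg}, $G$ is a higher rank group with Lie algebra $\fg$, and $A<G$ is the identity component of a maximal $\R$-split torus. Traces of $\Ad$ are taken over $\F$. Uniform discreteness refers to a left-invariant metric.

A \emph{$G$-space} is a standard probability space with a measure preserving action. A \emph{cocycle} is a measurable map $c:G\times X\to B$ with $c(gg',x)=c(g,g'x)c(g',x)$. We say that $c$ \emph{reduces} to $B'<B$ if $b(gx)^{-1}c(g,x)b(x)\in B'$ for some measurable $b:X\to B$. A measurable map $\xi$ from $X$ to a $B$-space is \emph{$g$-equivariant} if $\xi(gx)=c(g,x)\xi(x)$, and \emph{equivariant} if this holds for all $g$. All such identities are understood for each $g$ and almost every $x$. Varieties are quasi-projective.

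\section{Tilted model sets and their hulls}\label{SecTilt}

\subsection{Tools from ergodic theory}
Besides Kazhdan's property (T) for $G$, we use the following results.

\begin{itemize}
\item[(HM)] \emph{Moore and Howe--Moore} \cite[Ch.~2]{Zim}. The matrix coefficients of a unitary representation of $G$ without non-zero fixed vectors vanish at infinity. In particular, in any unitary representation, a vector fixed by some $a\in A\setminus\{e\}$ is fixed by $G$.

\item[(FB)] \emph{Furstenberg's form of Borel density} \cite[Sec.~3.2]{Zim}. Let $G$ act on a real variety through a continuous homomorphism to a linear algebraic group acting algebraically. Then every finite invariant measure is carried by the fixed points.

\item[(Z1)] \emph{Algebraic hulls} \cite[Sec.~9.2]{Zim}. A cocycle from an ergodic $G$-space to a real algebraic group reduces to a minimal algebraic subgroup, which is unique up to conjugacy. Over a suitable finite ergodic extension this hull is replaced by its Zariski identity component.

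\item[(Z2)] \emph{Amenable targets} \cite[Thm.~9.1.1]{Zim}. A cocycle from an ergodic $G$-space to an amenable Lie group reduces to a compact subgroup.

\item[(Z3)] \emph{Superrigidity} \cite[Thm.~5.2.5]{Zim}. Let $\bS$ be a connected adjoint $\R$-simple group with $\bS(\R)$ non-compact. A cocycle from an ergodic $G$-space to $\bS(\R)$ with algebraic hull $\bS$ is cohomologous to a continuous homomorphism $G\to\bS(\R)$.

\item[(R)] \emph{Ratner's theorem} \cite{Rat}. Let $\Gamma$ be a discrete subgroup of a Lie group $L$, not necessarily a lattice. Let $U<L$ be generated by $\Ad$-unipotent one-parameter subgroups. Then every ergodic $U$-invariant probability measure on $L/\Gamma$ is the homogeneous measure on a set $lS\Gamma/\Gamma$, where $S\supset l^{-1}Ul$ is a closed connected subgroup in which $S\cap\Gamma$ is a lattice.
\end{itemize}

We also record a standard fact which was used in the introduction.

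\begin{lemma}\label{dense}
If $\Gamma_G$ is an arithmetic group in $G$, then the closure of $\tau(\Gamma_G)$ is open in $\prod_{v\neq v_0}\bG_k(k_v)$.
\end{lemma}

\begin{proof}
By Borel density $\Gamma_G$ is Zariski dense in $\Res_{k/\Q}\bG_k$, so the Lie algebra of the closure is an ideal. Suppose that it omits some factors. Then the projection of $\Gamma$ to the product of these factors is discrete. Hence $\Gamma$ meets the kernel of the projection in a lattice \cite[Thm.~1.13]{Rag}. This is impossible, since the kernel is non-compact and the projection is injective on $\Gamma$.
\end{proof}

\subsection{Basic properties}
Fix an arithmetic scheme $(G,H,\Gamma)$ and a tilt $\theta$. Normalize $m_H$ so that $\Gamma$ has covolume one. The definition shows that $P_{gy}(W)=gP_y(W)$.

\begin{proposition}[Properties of tilted model sets]\label{tilted}
Let $W\subset H$ be compact of positive measure.
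\begin{enumerate}[(i)]
\item The sets $P_y(W)^{-1}P_y(W)$, $y\in Y$, lie in a common closed discrete subset of $G$.
\item The $G$-action on $(Y,m_Y)$ is ergodic. The law of $y\mapsto P_y(W)$ makes almost every $P_y(W)$ a measured FLC set.
\item If $\Gamma$ is uniform and $W$ is large enough, then every $P_y(W)$ is a Delone set.
\item The auto-correlation $\eta_W$ of this law is carried by $\Gamma_G$, and
\[
\eta_W(\{\gamma\})=m_H\big(W\cap\theta(\gamma)W\tau(\gamma)^{-1}\big).
\]
If $\theta$ is non-trivial, then $\eta_W(\{g\})\to0$ as $g\to\infty$ in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $y=(g,h)\Gamma$, attach to each point $p=g\gamma_0\in g\Gamma_G$ the internal coordinate $w(p):=\theta(p)^{-1}h\tau(\gamma_0)$. Then
\begin{equation}\label{internal}
w(p\gamma)=\theta(\gamma)^{-1}w(p)\tau(\gamma)\qquad(\gamma\in\Gamma_G).
\end{equation}

(i) By \eqref{internal}, a difference $\gamma$ of two points of $P_y(W)$ satisfies $\tau(\gamma)\in W^{-1}\theta(\gamma)W$. As $\Gamma$ is discrete, a compact subset of $G$ contains only finitely many such $\gamma$.

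(ii) A function in $L^2(Y)$ which is fixed by all $(a,\theta(a))$, $a\in A$, is fixed by the root groups of $G\times\{e\}$, by Mautner's lemma. It is therefore fixed by $G\times\{e\}$, and it is constant because $\tau(\Gamma_G)$ is dense in $H$. Next, unfolding gives
\begin{equation}\label{Siegel}
\int_Y\sum_{p\in g\Gamma_G}f(p,w(p))\,dm_Y=\int_{G\times H}f\,dm_G\,dm_H\qquad(f\geq0).
\end{equation}
So $P_y(W)$ is non-empty with positive probability, and hence almost surely. Finally, for an ergodic measure on a compact metrizable space, almost every orbit is dense in the support.

(iii) Choose compact sets $C_1\subset G$ and $C_2\subset H$ with $(C_1\times C_2)\Gamma=G\times H$. If $W\supset\theta(C_1)^{-1}C_2$, then every $P_y(W)$ meets $C_1$, and so does each of its left translates.

(iv) The formula follows from \eqref{internal} and \eqref{Siegel}. Put $C:=WW^{-1}$ and $B:=W\cap\theta(\gamma)W\tau(\gamma)^{-1}$. Then
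\[
m_H(B)\le m_H(BB^{-1})\le m_H\big(C\cap\theta(\gamma)C\theta(\gamma)^{-1}\big).
\]
The right-hand side is a matrix coefficient of the representation of $G$ on $L^2(H)$ by conjugation through $\theta$. If $\theta$ is non-trivial, then the centralizer of $\theta(G)$ is a null set. By (FB) the representation then has no non-zero fixed vector, and (HM) applies.
\end{proof}

\subsection{Examples}\label{SubsecExamples}

\begin{example}[Tilted Delone sets]
Every higher rank group $G$ admits an irreducible uniform lattice in $G\times G$ \cite[Cor.~18.7.4]{WM}, and this lattice is arithmetic. Passing to a finite index subgroup and restoring the compact factors, we obtain a uniform arithmetic scheme in which $H^0$ is the product of $G$ and a compact group. Let $\theta$ be the inclusion of this factor $G$. By Proposition \ref{tilted} we get measured FLC Delone sets whose auto-correlation coefficients tend to zero.
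\end{example}

\begin{example}[The exceptional set in Theorem \ref{main1} is needed]
Let $G=\SL_3(\R)$ and $\Lambda=\SL_3(\Z)$, and let $B_n$ be the ball of radius $n$ about $e$. Since $\Lambda$ is not uniform, we can choose $f_1,f_2,\ldots\in G$ such that $f_n^{-1}\Lambda f_m\cap B_n=\emptyset$ for $m<n$. We can also arrange that their entries generate a field of infinite transcendence degree. Choose decreasing normal subgroups $\Lambda_n$ of finite index in $\Lambda$ with $f_n^{-1}\Lambda_nf_n\cap B_n=\{e\}$.

To a point $(g_n\Lambda_n)_n$ of $\varprojlim G/\Lambda_n$ assign the set $\bigcup_ng_n\Lambda_nf_n$. This defines an ergodic invariant measure on FLC sets. None of these sets has its difference set inside a finitely generated group. Hence none is contained in a set $P_y(W)F$ with $F$ finite.
\end{example}

\section{Cocycles over discretely valued fields}\label{SecValued}

\subsection{Invariant lattices}
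In this section $K$ is a field of characteristic zero which is complete and separable for a non-trivial discrete absolute value. It need not be locally compact. Let $\cO$ be its valuation ring, $\varpi$ a uniformizer, and $\cL=\GL_n(K)/\GL_n(\cO)$ the set of $\cO$-lattices in $K^n$. This set is countable. We equip $K^n$ with the maximum norm. Throughout, $(X,\nu)$ is an ergodic $G$-space.

\begin{theorem}\label{valued}
For every cocycle $c:G\times X\to\GL_n(K)$ there is an equivariant map $X\to\cL$.
\end{theorem}

Fix $a\in A\setminus\{e\}$. By (HM) it acts ergodically on every ergodic $G$-space. Let $\bJ$ be a linear algebraic $K$-group. A subset of $\bJ(K)$ is \emph{bounded} if every regular function is bounded on it.

\begin{definition}
A cocycle $c:G\times X\to\bJ(K)$ is \emph{tight} if for each $\eps>0$ there is a bounded set $B\subset\bJ(K)$ such that $\nu\{x\mid c(a^m,x)\in B\}>1-\eps$ for all $m\in\Z$.
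\end{definition}

Tightness is unchanged if we pass to a cohomologous cocycle, to an extension of $X$, or to a finite extension of $K$. It is also unchanged under composition with a finite morphism of algebraic groups, such as an isogeny or a closed embedding. Indeed, a function which is integral over a ring of bounded functions is bounded.

Let $\bZ$ be a $\bJ$-variety. By the implicit function theorem, every $\bJ(K)$-orbit in $\bZ(K)$ is open in the set of $K$-points of its geometric orbit. The orbits are therefore locally closed, and the orbit space is countably separated (cf.\ \cite{BDL}). Consequently, a map $X\to\bZ(K)$ which is equivariant for an ergodic transformation takes values in a single $\bJ(K)$-orbit.

Theorem \ref{valued} rests on four lemmas.

\begin{lemma}\label{tightlattice}
Theorem \ref{valued} holds for tight cocycles.
\end{lemma}

\begin{lemma}\label{kazhdan}
Let $B$ be a Polish group, let $c:G\times X\to B$ be a cocycle, and let $\eps>0$.
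\begin{enumerate}[(i)]
\item If $B=\R$, then there is $r$ such that $\nu\{|c(g,\cdot)|\le r\}>1-\eps$ for all $g\in G$.
\item If $B$ is the increasing union of open subgroups $B_m$, then there is $m$ such that $\nu\{c(g,\cdot)\in B_m\}>1-\eps$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{centralizer}
Let $c:G\times X\to\bJ(K)$ be a cocycle and $\bZ$ a $\bJ$-variety. Then every $a$-equivariant map $X\to\bZ(K)$ is equivariant.
\end{lemma}

\begin{lemma}\label{simple}
Let $\bS$ be a connected absolutely simple adjoint $K$-group, and let $c:G\times X\to\bS(K)$ be a cocycle. Suppose that every $a$-equivariant map from $X$ to the $K$-points of an $\bS$-variety is almost everywhere equal to a point fixed by $\bS$. Then $c$ is tight.
\end{lemma}

We first deduce the theorem from the lemmas.

\begin{proof}[Proof of Theorem \ref{valued}]
By Lemma \ref{tightlattice} it suffices to show that $c$ is tight. For this purpose we may replace $K$ by a finite extension and $X$ by a finite ergodic extension. Among all such extensions, choose one over which $c$ reduces to an algebraic subgroup $\bJ<\GL_n$ of least possible dimension. Passing to an ergodic component of the skew product $X\times\bJ(K)/\bJ^0(K)$, we may assume that $\bJ$ is connected. Let $\mathbf U$ be its unipotent radical. Enlarging $K$, we may assume that $\bJ/\mathbf U$ is split. We may also assume that $c$ takes values in $\bJ(K)$.

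An $a$-equivariant map to a $\bJ$-variety is equivariant by Lemma \ref{centralizer}, and it takes values in one orbit. So $c$ reduces to the stabilizer of a point of this orbit. By minimality, that point is fixed by $\bJ$. Hence Lemma \ref{simple} shows that the image of $c$ in each simple adjoint quotient of $\bJ$ is tight.

For each character $\chi$ of $\bJ$, Lemma \ref{kazhdan}(i) applied to $\log|\chi\circ c|$ shows that $\chi\circ c$ is tight. The simple adjoint quotients and a basis of the characters together define an isogeny on $\bJ/\mathbf U$. Thus the image of $c$ in $(\bJ/\mathbf U)(K)$ is tight.

Choose a basis in which $\bJ$ is block upper triangular and $\mathbf U$ acts trivially on the diagonal blocks. The diagonal blocks of $c$ are then tight. By Lemma \ref{tightlattice}, $c$ reduces to the group $B$ of block upper triangular matrices whose diagonal blocks are invertible over $\cO$. Let $B_m\subset B$ consist of the matrices whose $(i,j)$-block has norm at most $|\varpi|^{-m(j-i)}$ for all $i<j$. These are bounded open subgroups which exhaust $B$. By Lemma \ref{kazhdan}(ii), $c$ is tight.
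\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{tightlattice}]
The group $G$ acts on $X\times\cL$ by $g(x,\fm)=(gx,c(g,x)\fm)$, preserving the product of $\nu$ and counting measure. For $N,r\in\mathbb N$ put
\begin{align*}
f_N(x,\fm)&:=\tfrac1N\,\big|\{0\le m<N\mid c(a^m,x)\fm\subset\cO^n\}\big|,\\
u_{N,r}(x)&:=\tfrac1N\,\big|\{0\le m<N\mid \|c(a^m,x)^{\pm1}\|\le r\}\big|.
\end{align*}
Along a common subsequence these functions have weak-$*$ limits $f$ and $u_r$ in $L^\infty$. The function $f$ is $a$-invariant. By tightness, $u_r$ increases to $1$ almost everywhere.

Suppose that $u_r(x)>1/2$. If $\fm$ lies in the ball of radius $1/r$, then $f(x,\fm)\ge u_r(x)>1/2$. If $\fm$ does not lie in the ball of radius $r$, then $f(x,\fm)\le1-u_r(x)<1/2$. Hence the sum $\fm_x$ of all $\fm$ with $f(x,\fm)>1/2$ is a bounded open $\cO$-module, that is, a lattice.

The indicator function of the graph of $x\mapsto\fm_x$ is an $a$-invariant unit vector in $L^2(X\times\cL)$. By (HM) it is $G$-invariant.
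\end{proof}

\begin{proof}[Proof of Lemma \ref{kazhdan}]
Put $\ell(b):=|b|$ in case (i), and $\ell:=\sum_m(1-\chi_{B_m})$ in case (ii). In both cases $\ell$ is continuous and conditionally of negative type. By Schoenberg's theorem, the functions
\[
\phi_s(g):=\int_Xe^{-s\,\ell(c(g,x))}\,d\nu(x)\qquad(s>0)
\]
are diagonal coefficients of measurable unitary representations of $G$ on separable Hilbert spaces. So they are continuous and positive definite. As $s\downarrow0$ they increase to $1$, uniformly on compact sets by Dini's theorem. By property (T) they converge uniformly on $G$. This gives both claims.
\end{proof}

\begin{proof}[Proof of Lemma \ref{centralizer}]
Let $b\in A\setminus\{e\}$, and let $\mathcal E$ be the set of $b$-equivariant maps $X\to\bZ(K)$, with the topology of convergence in measure. We claim that $\mathcal E$ is totally disconnected.

A finite tuple from $\mathcal E$ takes values in a single $\bJ(K)$-orbit in a power of $\bZ(K)$. Choose a tuple $\Xi$ for which the algebraic stabilizer has least dimension and, subject to this, fewest components. Write $\Xi(x)=h(x)q$ with $h:X\to\bJ(K)$ measurable. For $\xi\in\mathcal E$, the tuple $(\Xi,\xi)$ takes values in the orbit of some point $(q,q')$. By minimality, the stabilizer of $q$ fixes $q'$. It follows that $\xi(x)=h(x)q'$. Thus $\xi\mapsto q'$ is a continuous injection of $\mathcal E$ into the totally disconnected space $\bZ(K)$, and the claim follows.

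The group $G$ acts on measurable maps $X\to\bZ(K)$ by
\[
(g\xi)(x)=c(g,g^{-1}x)\,\xi(g^{-1}x).
\]
This action is continuous, since it comes from a measurable homomorphism to the Polish group $L^0(X,\bJ(K))\rtimes\operatorname{Aut}(X,\nu)$. The connected centralizer $Z_G(b)^0$ preserves $\mathcal E$. By the claim it fixes $\mathcal E$ pointwise.

Now let $\xi$ be $a$-equivariant. Taking $b=a$, we see that $\xi$ is fixed by $A$. It is then fixed by $Z_G(b)^0$ for every $b\in A\setminus\{e\}$. Since $\dim A\ge2$, every root has a non-trivial kernel in $A$. Hence these centralizers generate $G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{simple}]
We begin with a criterion for tightness. Let $V$ be a non-trivial representation of $\bS$, so that $\bS\to\SL(V)$ is a closed embedding. Suppose that there is an $a$-equivariant family $(\mu_x)$ of probability measures on the set of ultrametric norms on $V$, taken up to scaling. We claim that $c$ is then tight.

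Since $K$ is complete, every norm $N$ is equivalent to a fixed maximum norm $\|\cdot\|$. Let $\kappa(N)<\infty$ be the ratio of the supremum and the infimum of $N/\|\cdot\|$. For $s\in\SL(V)$ we have $\|s^{\pm1}\|\ge1$ and
\[
\|s\|\,\|s^{-1}\|\le\kappa(N)\,\kappa(N\circ s^{-1}).
\]
The skew product transformation defined by $a$ preserves $\int\delta_x\otimes\mu_x\,d\nu$. So for $s=c(a^m,x)$ both factors on the right have a distribution which is independent of $m$. This proves the claim.

Now let $V$ be the adjoint representation, which is irreducible. Let $\mathcal N$ be the space of non-zero ultrametric seminorms on $V$ up to scaling. If we normalize their maximum on a basis to be $1$, these seminorms are $1$-Lipschitz. Hence $\mathcal N$ is compact and metrizable under pointwise convergence. By the Markov--Kakutani theorem there is an $a$-equivariant family $(\mu_x)$ of probability measures on $\mathcal N$. By ergodicity we may condition these measures so that the kernel has a fixed dimension $d<\dim V$. If $d=0$, the criterion applies.

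Suppose that $d>0$. Taking kernels, we obtain an $a$-equivariant family $(\mu'_x)$ on the projective space of $\bigwedge^dV$, carried by decomposable vectors. Let $r$ be the least dimension of a subspace of $\bigwedge^dV$ with positive $\mu_x'$-measure. Distinct subspaces of dimension $r$ meet in null sets, so those of maximal measure form a finite set. By ergodicity, $r$ and the size of this set do not depend on $x$. We thus have an $a$-equivariant map to a symmetric power of a Grassmannian. By hypothesis it is constant and $\bS$-fixed. As $\bS$ is connected, each member $V'$ of the finite set is $\bS$-invariant.

The subspace $V'$ contains a non-zero decomposable vector. Since $V$ is irreducible and $0<d<\dim V$, it follows that $\bS$ acts non-trivially on $V'$. The normalized restriction of $\mu'_x$ to $\mathbb P(V')$ gives measure zero to proper subspaces. Hence $r+1$ independent samples from it almost surely form a projective frame. A projective frame determines a basis up to a common scalar, and so a maximum norm up to scaling. The law of this norm is $a$-equivariant, and the criterion applies to $V'$.
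\end{proof}

\section{The parametrization map of an FLC set}\label{SecParam}

\subsection{Carriers}\label{SubsecCarriers}
Fix a measured FLC set $(P_0,\nu)$ and write $X:=X^\times$. Let $\Lambda_0$ be the countable group generated by $P_0^{-1}P_0$. Every $P\in X$ satisfies $P^{-1}P\subset P_0^{-1}P_0$ \cite[Lemma 4.6]{BH}, and so lies in a single left coset of $\Lambda_0$.

\begin{definition}
A subgroup $\Lambda<\Lambda_0$ is a \emph{carrier} if there is a measurable map $\psi:X\to G$ such that $P\subset\psi(P)\Lambda_0$ and the cocycle
\begin{equation}\label{alpha}
\alpha(g,P):=\psi(gP)^{-1}g\,\psi(P)
\end{equation}
takes values in $\Lambda$.
\end{definition}

If $\psi(P)\in P$ is any Borel selection, then $\alpha(g,P)\in P^{-1}P$. So $\Lambda_0$ is a carrier. The next lemma is our means of shrinking it.

\begin{lemma}\label{reduce}
Let $\Lambda$ be a carrier with cocycle $\alpha$, and let $\Omega$ be a countable $\Lambda$-set.
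\begin{enumerate}[(i)]
\item If there is an equivariant map $X\to\Omega$, then the stabilizer of some point of $\Omega$ is a carrier.
\item Suppose that $L^2(X\times\Omega)$ has a non-zero $G$-fixed vector, or that some extension of $X$ admits an equivariant map to $\Omega$. Then the stabilizer of some non-empty finite subset of $\Omega$ is a carrier.
\item $\Lambda$ is dense in $G$ for the real Zariski topology.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By ergodicity the map has the form $P\mapsto\lambda(P)\omega$ with $\omega\in\Omega$ and $\lambda:X\to\Lambda$ measurable. Replace $\psi$ by $\psi\lambda$.

(ii) In the second case, the conditional distribution of the map given $P$ is a non-zero fixed vector in $L^2(X\times\Omega)$. Given such a vector $f$, the points at which $|f(P,\cdot)|$ is maximal form a non-empty finite set which depends equivariantly on $P$. Apply (i) to the set of finite subsets of $\Omega$.

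(iii) Let $Z$ be the Zariski closure of $\Lambda$ in $G$. The map $P\mapsto\psi(P)Z$ sends $\nu$ to an invariant probability measure on $G/Z$. By (FB) we have $Z=G$.
\end{proof}

Let us call a carrier \emph{integral} if the numbers $\tr\Ad(\lambda)$, $\lambda\in\Lambda$, are algebraic integers which generate a number field. We refer to this field as its \emph{trace field}.

\begin{proposition}\label{integral}
There exists an integral carrier.
\end{proposition}

\begin{proof}
Write $\Lambda_0$ as an increasing union of finitely generated subgroups $\Lambda_m$, $m\geq1$. By Lemma \ref{kazhdan}(ii) there is $m$ with $\nu\{\alpha(g,\cdot)\in\Lambda_m\}>1/2$ for all $g$. So the indicator function of $X\times\{\Lambda_m\}$ in $L^2(X\times\Lambda_0/\Lambda_m)$ has inner product at least $1/2$ with each of its translates. The vector of least norm in the closed convex hull of its orbit is therefore a non-zero fixed vector. The stabilizer of a non-empty finite subset of $\Lambda_0/\Lambda_m$ lies in a finitely generated group. By Lemma \ref{reduce}(ii) there is thus a carrier $\Lambda$ with $\Ad(\Lambda)\subset\GL_n(R)$, where $R\subset\F$ is a finitely generated ring and $n=\dim_\F\fg$.

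Let $E$ be the fraction field of $R$. There are finitely many discrete valuations of $E$ such that every element of $R$ which is integral at all of them is an algebraic integer (cf.\ \cite{AS}). We recall the argument. By Noether normalization, $R[1/N]$ is integral over a polynomial ring $\Z[1/N][t_1,\dots,t_d]$ for some $N$. On $\Q(t_1,\dots,t_d)$ consider minus the total degree and the Gauss valuations at the primes dividing $N$. Take all of their extensions to $E$. If $x\in R$ is integral at these, then its minimal polynomial over $\Q(t_1,\dots,t_d)$ has coefficients in $\Z[1/N][t_1,\dots,t_d]$ which are constant and integral at the primes dividing $N$. So the coefficients lie in $\Z$.

Let $K$ be the completion of $E$ at the first of these valuations. Apply Theorem \ref{valued} to $\Ad\circ\alpha$, and then Lemma \ref{reduce}(i). We obtain a smaller carrier which stabilizes a lattice in $K^n$, so that its traces are integral at this valuation. Repeat the step for each of the remaining valuations. The traces of the final carrier are algebraic integers in $E$. Since $E$ is finitely generated, its algebraic elements form a number field.
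\end{proof}

From now on we fix an integral carrier $\Lambda$ whose trace field $k$ has least possible degree, together with $\psi$ and $\alpha$ as in \eqref{alpha}.

A theorem of Vinberg \cite[Thm.~1]{Vin} states that a Zariski dense subgroup of $\bG$ whose adjoint traces lie in $\cO_k$ preserves an $\cO_k$-lattice in the adjoint representation. Hence there is a $k$-form $\bG_k$ such that $\Lambda$ lies in an arithmetic subgroup of $\bG_k(k)$. This form induces the given $\F$-structure, because the Zariski dense set $\Lambda$ is rational for both. If $\F=\C$, then $k\not\subset\R$ by Lemma \ref{reduce}(iii). So $k$ is dense in $\F$. We do not yet know that $\Lambda$ has finite index in an arithmetic subgroup.

\begin{lemma}\label{resdense}
Every carrier $\Lambda'<\Lambda$ is Zariski dense in $\Res_{k/\Q}\bG_k$.
\end{lemma}

\begin{proof}
By minimality, $\Lambda'$ has trace field $k$. Over $\C$, the restriction of scalars is the product of the simple groups $\bG_k^\sigma$, indexed by the embeddings $\sigma:k\to\C$. By Lemma \ref{reduce}(iii) the Zariski closure of $\Lambda'$ maps onto each factor. If it were proper, then by Goursat's lemma two of its coordinates $\sigma\ne\sigma'$ would be related by an isomorphism. Then $\sigma$ and $\sigma'$ would agree on $\tr\Ad(\Lambda')$, which generates $k$.
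\end{proof}

\subsection{The archimedean places}
For an archimedean place $v\ne v_0$ of $k$ put $H_v:=\bG_k(k_v)$, and let $\tau_v:\Lambda\to H_v$ be the inclusion. The next proposition needs no integrability assumption, because $H_v$ has the same absolute type as $G$.

\begin{proposition}\label{arch}
The cocycle $\tau_v\circ\alpha$ either reduces to a compact subgroup of $H_v$, or is cohomologous to a continuous homomorphism $\theta_v:G\to H_v$.
\end{proposition}

\begin{proof}
Regard $H_v$ as a real algebraic group, and let $\bJ$ be the algebraic hull of $\tau_v\circ\alpha$. If $\bJ(\R)$ is amenable, then (Z2) gives the first alternative.

Otherwise, use (Z1) to pass to a finite ergodic extension $X'$ over which the hull is $\bJ^0$. This group has an adjoint $\R$-simple quotient $\bS$ with $\bS(\R)$ non-compact. The projected cocycle has hull $\bS$. By (Z3) it is cohomologous to a homomorphism with Zariski dense image. Hence $\Lie\bS(\R)\cong\fg$. By Levi's theorem, $\mathfrak j:=\Lie\bJ(\R)$ contains a copy $\fg'$ of $\fg$.

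We regard $\mathfrak j$ as a real subalgebra of $\fl:=\Lie(H_v)\otimes_{k_v}\C$, which is a complex simple Lie algebra of dimension $\dim_\F\fg$. If $\F=\C$, then $\fg'=\mathfrak j=\fl$ for dimension reasons. If $\F=\R$, then $\fg'\otimes_\R\C$ is simple and maps isomorphically onto $\fl$. So $\fg'$ is a real form of $\fl$, and hence a maximal real subalgebra. Since $\mathfrak j$ has a quotient isomorphic to $\fg$, it is not $\fl$, and again $\mathfrak j=\fg'$.

Thus $\bJ^0$ is the whole adjoint group or one of its real forms, and $\bJ^0\to\bS$ is an isomorphism. We conclude that there are a homomorphism $\theta_v:G\to H_v$ whose image has trivial centralizer, and a measurable map $h:X'\to H_v$, such that
\[
\tau_v(\alpha(g,P))=h(gx)^{-1}\theta_v(g)h(x)\qquad\text{for $x\in X'$ above $P$.}
\]
The map $(x,x')\mapsto h(x)h(x')^{-1}$ on the fibre product $X'\times_XX'$ intertwines the $G$-action with conjugation through $\theta_v$. By (FB) it takes values in the centralizer of $\theta_v(G)$, which is trivial. Hence $h$ descends to $X$.
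\end{proof}

\subsection{The proof of Theorem \ref{main1}}
Let $H':=\prod_{v\ne v_0}H_v$ and $\tau:=(\tau_v)$. We combine the conclusions of Proposition \ref{arch}, setting $\theta_v$ equal to the trivial homomorphism at the places of the first kind. This gives a homomorphism $\theta:G\to H'$, a compact subgroup $M<H'$ centralizing $\theta(G)$, a cocycle $m:G\times X\to M$ and a measurable map $h:X\to H'$ such that
\begin{equation}\label{hequation}
h(gP)\,\tau(\alpha(g,P))=\theta(g)\,m(g,P)\,h(P).
\end{equation}

\emph{Step 1: the internal group.} Let $H:=\tau(\Lambda)(H')^0$. This is an open subgroup of finite index in $H'$, and $\theta(G)\subset(H')^0$. By \eqref{hequation} and ergodicity, $h$ takes values in a single double coset $Mh_0H$. Multiplying $h$ on the left by an $M$-valued function, and changing $m$ accordingly, we may assume that $h(P)\in h_0H$. Now replace $h$ by $h_0^{-1}h$, and conjugate $\theta$, $m$ and $M$ by $h_0^{-1}$. Then $h$ takes values in $H$, and by \eqref{hequation} so does $m$. We replace $M$ by $M\cap H$.

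Put $L:=G\times H$, and let $\Gamma<L$ be the graph of $\tau$, which we identify with $\Lambda$. It is discrete, because $\Lambda$ lies in an arithmetic group. Moreover $L=L^0\Gamma$.

\emph{Step 2: $\Gamma$ is a lattice.} Let $G$ act on $X\times M$, equipped with $\nu\otimes m_M$, by $g(P,u):=(gP,u\,m(g,P)^{-1})$. Define
\[
\Phi:X\times M\to L,\qquad\Phi(P,u):=(\psi(P),uh(P)).
\]
By \eqref{alpha} and \eqref{hequation},
\begin{equation}\label{Phi}
\Phi(g(P,u))=(g,\theta(g))\,\Phi(P,u)\,\alpha(g,P)^{-1}.
\end{equation}
So $\Phi$ induces an equivariant map to $L/\Gamma$.

Let $\tilde\nu$ be a typical ergodic component of $\nu\otimes m_M$. It projects to $\nu$. The graph of $\theta$ is generated by unipotent one-parameter subgroups. By (R), the image of $\tilde\nu$ in $L/\Gamma$ is the homogeneous measure on a set $lS\Gamma/\Gamma$, where $S$ is connected and $\Gamma':=S\cap\Gamma$ is a lattice in $S$.

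For $\tilde\nu$-almost every $(P,u)$ we thus have $\Phi(P,u)\in lS\gamma^{-1}$ for a unique coset $\gamma\Gamma'\in\Gamma/\Gamma'$. By \eqref{Phi} this coset depends equivariantly on $(P,u)$. By Lemma \ref{reduce}(ii), the stabilizer of a non-empty finite subset of $\Gamma/\Gamma'$ is a carrier. A finite index subgroup of this stabilizer lies in a conjugate of $\Gamma'$. Lemma \ref{resdense} therefore shows that $\Gamma'$ is Zariski dense in the connected group $\Res_{k/\Q}\bG_k$.

Since $\Gamma'$ normalizes $\Lie S$, it follows that $\Lie S$ is an ideal of $\Lie L$. The non-trivial group $\Gamma'<S$ projects injectively to each simple factor, so this ideal omits no factor. Hence $S=L^0$. In particular $\Gamma$ is a lattice in $L$, and the image of $\tilde\nu$ is the invariant measure $m_Y$ on $Y:=L/\Gamma$.

\emph{Step 3: properties (i)--(iii).} Being a lattice, $\Gamma$ has finite index in the arithmetic subgroup containing it. Thus $\Gamma_G:=\Lambda$ is an arithmetic group in $G$. By Lemma \ref{dense}, $\tau(\Gamma_G)$ is dense in $H$. So $(G,H,\Gamma)$ is an arithmetic scheme, and (i) holds because $\Lambda<\Lambda_0$.

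Define
\[
\beta(P):=M(\psi(P),h(P))\Gamma .
\]
By \eqref{Phi} this map is equivariant, and by Step 2 it satisfies (ii).

Choose increasing compact sets $W_n=MW_n$ exhausting $H$, and increasing finite sets $F_n$ exhausting $\Lambda_0$. For almost every $P$, the point $\psi(P)$ lies in $P_{\beta(P)}(W_n)$ as soon as $\theta(\psi(P))^{-1}h(P)\in W_n$. Since $P\subset\psi(P)\Lambda_0$, the equivariant subsets $P\setminus P_{\beta(P)}(W_n)F_n$ decrease to the empty set. The density of $P$ is finite by uniform discreteness, so their densities tend to zero. This proves (iii).

\emph{Step 4: uniqueness.} Suppose that two sets of data, indexed by $i=1,2$, satisfy (ii) and (iii). Denote the two arithmetic groups in $G$ by $\Delta_1$ and $\Delta_2$. By (iii) there are windows $W_i$ and elements $f_i\in G$ such that
\[
Q:=P_{\beta_1(P)}(W_1)f_1\cap P_{\beta_2(P)}(W_2)f_2
\]
has positive density. By ergodicity $Q$ is almost surely non-empty. Put $f:=f_1f_2^{-1}$, and let $\Gamma_3<\Gamma_1$ correspond to $\Delta_1\cap f\Delta_2f^{-1}$. The set $Qf_1^{-1}$ lies in a single left coset of this intersection. Hence the representatives $(g,h)$ of $\beta_1(P)$ with $g\in Qf_1^{-1}$ determine a single point of $M_1\backslash(G\times H_1)/\Gamma_3$, which depends equivariantly on $P$.

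Lift the distribution of this point to an $M_1$-invariant measure on $(G\times H_1)/\Gamma_3$. The lift is a $G$-invariant probability measure which projects to $m_{Y_1}$. Since $m_{Y_1}$ is ergodic, almost every ergodic component projects to $m_{Y_1}$ as well. The covering is countable, so such a component is absolutely continuous. By (R) it is the homogeneous measure on an open orbit. Thus $\Gamma_3$ is a lattice, and has finite index in $\Gamma_1$. By symmetry, $\Delta_1$ and $f\Delta_2f^{-1}$ are commensurable. \qed

\begin{remark}
The proof uses only that $P$ is an ergodic invariant random set of positive finite density whose differences lie in a fixed countable set.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor1}]
In both parts, necessity follows from Theorem \ref{main1}. Sufficiency follows from Proposition \ref{tilted}(ii). For (i) we note that $P_y(W)$ has a left translate inside $\Gamma_G$, and for (ii) we take $W=MW$.

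A non-trivial unipotent element of $G$ acts on the Poisson process as a Bernoulli shift, so it has positive entropy on every non-trivial factor. On the non-trivial space $M\backslash Y$ it has zero entropy, since it acts on $Y$ by a unipotent translation. Hence $M\backslash Y$ is not a factor of the Poisson process.
\end{proof}

\section{The auto-correlation of an FLC set}\label{SecAuto}

We keep the notation of Theorem \ref{main1}.

\begin{proof}[Proof of Theorem \ref{main2}]
(i) $\Rightarrow$ (ii): By Theorem \ref{main1}(iii) there are $W$ and $f$ such that $Q:=P\cap P_{\beta(P)}(W)f$ has positive density. If $\theta$ is trivial, then
\[
Q^{-1}Q\subset\Delta:=f^{-1}\tau^{-1}(W^{-1}W)f .
\]
The set $\Delta^{-1}\Delta$ is closed and discrete, so $\Delta$ is uniformly discrete.

(ii) $\Rightarrow$ (iii): Let $B\subset G$ be a compact neighbourhood of $e$, and put $N_g:=|Q\cap gB|$. This is a bounded function on $X^\times$. By (HM),
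\[
\int N_eN_g\,d\nu\to\big(\dens(Q)\,m_G(B)\big)^2>0\qquad(g\to\infty).
\]
On the other hand, there is $C$ with $|\Delta\cap zB|\le C$ for all $z\in G$. Sorting pairs of points by their difference, we get
\begin{align*}
\int N_eN_g\,d\nu&=\int_B\ \sum_{\delta\in\Delta\cap x^{-1}gB}\dens(Q\cap Q\delta^{-1})\,dm_G(x)\\
&\le C\,m_G(B)\sup_{\delta\in B^{-1}gB}\eta_\nu(\{\delta\}).
\end{align*}
The sets $B^{-1}gB$ leave every compact set as $g\to\infty$, and (iii) follows.

(iii) $\Rightarrow$ (i): Suppose that $\theta$ is non-trivial. Given $\eps>0$, choose $W$ of positive measure and $F$ as in Theorem \ref{main1}(iii). Right translations preserve densities, as $G$ is unimodular. Using Theorem \ref{main1}(ii), we obtain
\[
\eta_\nu(\{g\})\le2\eps+\sum_{f,f'\in F}\eta_W(\{fg(f')^{-1}\}).
\]
By Proposition \ref{tilted}(iv) the finite sum tends to zero as $g\to\infty$. Since $\eps$ was arbitrary, $\eta_\nu(\{g\})\to0$.

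The last assertion of the theorem is the first example in Subsection \ref{SubsecExamples}.
\end{proof}

\section{FLC Delone sets in algebraic groups}\label{SecAlg}

\subsection{An infinitesimal criterion for algebraicity}
In this section $G=\bG(\R)^0$, where $\bG<\GL_n$ is any real algebraic group. Fix a basis $X_1,\dots,X_d$ of its Lie algebra $\fg$, and let $\mu=(\mu_{ij}^l)\in\R^{d^3}$ be the structure constants. Changes of basis give an action of $\GL_d$ on the space of such tensors, which is defined over $\Q$.

By a \emph{derivation} we mean an additive map $D:\R\to\R$ satisfying the Leibniz rule. No continuity is required. We apply derivations to matrices and tensors entry by entry. Theorem \ref{main3} is the combination of the following two lemmas.

\begin{lemma}\label{tangent}
Under the hypothesis of Theorem \ref{main3}, for every derivation $D$ the vector $D\mu$ is tangent at $\mu$ to the orbit $\GL_d(\R)\mu$.
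\end{lemma}

\begin{lemma}\label{orbit}
If $D\mu$ is tangent to $\GL_d(\R)\mu$ for every derivation $D$, then this orbit contains a point with algebraic coordinates.
\end{lemma}

\begin{proof}[Proof of Corollary \ref{cor2}]
A simply connected nilpotent Lie group $N$ is algebraic and amenable, and the hull of a Delone set is compact. So necessity follows from Theorem \ref{main3}.

For the converse we recall the known construction \cite{BH,MaNil}. Suppose that the Lie algebra of $N$ is defined over a real number field. Restriction of scalars gives a uniform lattice in a product $N\times H$ of nilpotent groups which projects injectively to $N$. A sufficiently large compact window then yields an FLC Delone set.

Finally, there are uncountably many isomorphism classes of real nilpotent Lie algebras of dimension $7$. Only countably many of them have algebraic structure constants.
\end{proof}

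\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{tangent}]
Let $\R[\epsilon]$, with $\epsilon^2=0$, be the ring of dual numbers. The map $s(r):=r+\epsilon D(r)$ is a ring homomorphism $\R\to\R[\epsilon]$. Applying $s$ to the equations of $\bG$, we obtain a smooth group scheme over $\R[\epsilon]$. Let $\widetilde G<\GL_n(\R[\epsilon])$ be the real Lie group of its points which reduce modulo $\epsilon$ to points of $G$.

The map $s$ defines a homomorphic section $G\to\widetilde G$, which is in general discontinuous. The fibre of $\widetilde G$ over $g$ is the affine space $s(g)+\epsilon g\fg$. The Lie algebra of $\widetilde G$ has the real basis $s(X_i),\epsilon X_i$ $(1\le i\le d)$, and
\begin{equation}\label{bracket}
[s(X_i),s(X_j)]=\sum_l\big(\mu_{ij}^l+\epsilon D\mu_{ij}^l\big)\,s(X_l).
\end{equation}
We use the FLC set to replace $s$ by a continuous homomorphic section.

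Let $P_0$ be the given set, and let $\nu$ be an invariant probability measure on its hull $X$. Since $P_0$ is a Delone set, some compact set $C$ meets every $P\in X$. Choose a Borel selection $\psi(P)\in P\cap C$, and define $\alpha$ by \eqref{alpha}. Then
\[
\alpha(g,P)\in P_0^{-1}P_0\cap C^{-1}gC .
\]
By finite local complexity, $\alpha(g,\cdot)$ takes only finitely many values for each $g$. Let $j:G\to\widetilde G$ be a Borel section which is bounded on $C$, and put
\[
\tilde\alpha(g,P):=j(\psi(gP))\,s(\alpha(g,P))\,j(\psi(P))^{-1}.
\]
This is a Borel cocycle with values in $\widetilde G$, and it lies over $g$. Write $\tilde\alpha(g,P)=g+\epsilon B(g,P)$. Then $B(g,\cdot)$ is bounded for each $g$, and the cocycle identity reads
\[
B(gg',P)=B(g,g'P)\,g'+g\,B(g',P).
\]
This identity is linear in $B$, and the fibres of $\widetilde G$ are affine. Since $\nu$ is invariant, the map
\[
g\mapsto g+\epsilon\int_XB(g,P)\,d\nu(P)
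\]
is therefore a homomorphism $G\to\widetilde G$. It is Borel, and hence smooth.

Its derivative has the form $X_i\mapsto s(X_i)+\epsilon TX_i$ for a linear map $T:\fg\to\fg$. The derivative preserves brackets, so \eqref{bracket} gives
\[
\sum_l(D\mu_{ij}^l)X_l=T[X_i,X_j]-[TX_i,X_j]-[X_i,TX_j].
\]
Thus $D\mu$ is the derivative of $\exp(tT)\mu$ at $t=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{orbit}]
Let $\bZ$ be the smallest subvariety defined over $\Q$ which contains $\mu$. Then $\mu$ is a generic point of $\bZ$, and in particular a smooth point. The real tangent vectors to $\bZ$ at $\mu$ correspond to the derivations $\Q(\mu)\to\R$, and all of these extend to derivations of $\R$. By hypothesis, $T_\mu\bZ$ is therefore contained in the tangent space of the orbit. Let $r$ be the dimension of the orbit.

Let $\bZ'$ be the Zariski closure of $\GL_d\cdot\bZ$. It is defined and irreducible over $\Q$. The action map $\GL_d\times\bZ\to\bZ'$ has a differential of rank $r$ at every point $(g,\mu)$. These points lie in no proper subvariety defined over $\Q$. So $r$ is the generic rank, and $\dim\bZ'=r$.

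The singular locus of $\bZ'$ is a proper $\GL_d$-invariant subvariety defined over $\Q$, so it does not contain $\mu$. Near $\mu$ the set $\bZ'(\R)$ is thus a manifold of dimension $r$, and the orbit $\GL_d(\R)\mu$ contains a neighbourhood of $\mu$ in it. By the Tarski--Seidenberg theorem, the points with real algebraic coordinates are dense in $\bZ'(\R)$. One of them lies in the orbit.
\end{proof}

\end{document}
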